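\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{ques}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{fact}[lemma]{Fact}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\mM}{\mathcal{M}}
\newcommand*{\mL}{\mathcal{L}}
\newcommand*{\mO}{\mathcal{O}}
\newcommand*{\mP}{\mathcal{P}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\om}{\omega}
\newcommand*{\ob}{\overline{\omega}}
\renewcommand*{\phi}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ow}{ow}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Hilbert's tenth problem for meromorphic functions]{On Hilbert's tenth problem for non-archimedean meromorphic functions in residue characteristic zero}
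\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integers are Diophantine in the field of meromorphic functions on the affine line over a complete algebraically closed non-archimedean field of residue characteristic zero. Hence Hilbert's tenth problem for this field of functions is unsolvable.
\end{abstract}

\maketitle

\section{Introduction}\label{S-intro}

Let $k$ be an algebraically closed field which is complete for a nontrivial non-archimedean absolute value and has residue characteristic zero. Let $\mM$ be the field of meromorphic functions of a variable $z$ on $k$, that is, the fraction field of the ring of everywhere convergent power series. Our main result says that $\Z$ is a Diophantine subset of $\mM$, with coefficients in $\Z[z]$. Consequently no algorithm decides whether a polynomial equation over $\Z[z]$ has a solution in $\mM$, and the first order theory of $\mM$ in the pure language of rings is undecidable. The basic example of such a $k$ is the completion of the field of complex Puiseux series.

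For non-archimedean entire functions Hilbert's tenth problem was answered negatively by Lipshitz and Pheidas \cite{L-P}. Vidaux \cite{Vid} obtained a negative answer for meromorphic functions in characteristic zero, but only after adding to the language a predicate for the functions vanishing at the origin. This left open the problem for polynomial equations alone. In odd characteristic Pasten \cite{Pas} proved first order undecidability, while his existential result again uses vanishing conditions. We know of no earlier proof that even the full theory of our field $\mM$ is undecidable.

The difficulty is to recognize by equations the order of a function at a point. Over function fields this is usually done with quadratic forms, using arithmetic in the field of constants, as in Denef \cite{Den} and Kim--Roush \cite{K-R}. Here the constants are algebraically closed, and one meets the same obstacle as in the well known problem of the decidability of $\CC(z)$ (see \cite{Koe}).

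We replace the quadratic form by the equation
$$
G\,w^2=\prod_{i=0}^{4}\bigl((z^2-c^2)f_i^2-e_1\bigr)\bigl((z^2-c^2)f_i^2-e_2\bigr)\,, \leqno(1)
$$
where $c, e_1, e_2$ are nonzero constants. If it has a solution $w, f_0,\dots, f_4$, then $G$ has even order at $c$. Most of the paper is spent on a converse for sufficiently many $G$. We construct five transcendental maps from double covers of the line to a Tate curve, in such a way that their unwanted branch points cancel in pairs. The obstruction to prescribing the remaining branch points is a finite tuple of series in $\Z[[t]]$. We remove it one power of $t$ at a time, by adding branch points further and further away. These corrections come with integer multiplicities only, and in residue characteristic zero $\Z$ is discrete in $k$. This is why the whole construction has to be carried out without denominators.

The passage from (1) to undecidability follows known lines. We use the twisted elliptic curve of \cite{Den}, which was brought to meromorphic functions in \cite{Vid}. From \cite{K-R} we take the idea that it is enough to detect the parity of the order, and only for a supply of special functions. Building curves by opening nodes over a power series ring is the method of formal patching (see \cite{H-S}). Over $\CC$, infinitely many nodes were opened at once by Traizet \cite{Tra}.

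\section{Meromorphic functions}\label{S-mer}

We refer to \cite{F-P} for rigid analytic geometry and to \cite{Ber} for Berkovich spaces. Fix $t\in k$ with $0<|t|<1$. A \emph{monomial} is an element $\pm t^j$, $j\in\Z$; it is \emph{even} or \emph{odd} according to the parity of $j$. For nonzero meromorphic functions $f,g$ on some domain we write $f\sim g$ if their orders have the same parity at every point of this domain.

Recall that an entire function without zeros is constant, and that every effective divisor with finitely many points in each disc is the divisor of an entire function. This has the following standard consequence.

\begin{fact}\label{square}
Compatible meromorphic functions on the members of an admissible covering of the affine line define an element of $\mM$. Two nonzero elements $f,g\in\mM$ satisfy $f\sim g$ if and only if $f/g$ is a square in $\mM$.
\end{fact}

Two elliptic curves will be used. The first is $E\colon S^2=F(T)$, where $F(T)=T^3+T^2+T+1$. Its $j$-invariant is $128$, so it has good reduction over $k$ and no complex multiplication. The next lemma is essentially contained in \cite{Ber}, \cite{Den} and \cite{Vid}; we include the short argument.

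\begin{lemma}\label{denef}
1) An element $f\in\mM$ is constant if and only if $F(f)$ is a square in $\mM$.

2) Let $T=b+a/(z-c)$, where $a,b,c\in k$ and $aF(b)\neq 0$. If $X,Y\in\mM$ satisfy
$$
F(T)\,Y^2=F(X),\qquad Y\neq 0, \leqno(2)
$$
then $X/(TY)$ has at $c$ either a pole or an integer value. Every nonzero integer is such a value for some solution with $X,Y\in\Q(T)$.
\end{lemma}
\begin{proof}
The Berkovich space of $E$ has one point whose residue field is the function field of the reduction of $E$, and the complement of this point is a disjoint union of open discs. The residue field of a point of the Berkovich line is either the residue field of $k$ or a rational function field over it. Hence, by L\"uroth's theorem, an analytic map to $E$ from a connected open part of the line takes values in a single open disc. Since bounded entire functions are constant, 1) follows.

For large $r$ the function $F(T)$ has an analytic square root $S$ on $|z|>r$, so $(X,SY)$ maps this region to $E$. Its image lies in a disc, therefore the map extends to $z=\infty$. Thus $X$ and $Y$ are rational functions of $z$, and hence of $T$.

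Now $(T,S)\mapsto (X,SY)$ is a morphism $E\to E$ commuting with $-1$. It is therefore multiplication by an integer $n$ followed by translation by a $2$-torsion point $P$, and $n\neq 0$ because $Y\neq0$. Conversely, multiplication by any $n\neq 0$ gives a solution of (2) over $\Q(T)$. The function $T/S$ is a local parameter at the origin of $E$, which lies over $z=c$, and it has a pole at each point of order two because $F(0)\neq 0$. Since $X/(TY)$ is the quotient of $X/(SY)$ by $T/S$, it takes the value $n$ at $c$ if $P=0$, and has a pole there otherwise.
\end{proof}

The second curve is the Tate curve $k^*/t^{2\Z}$, whose $2$-torsion points are the classes of $\pm1,\pm t$.

\begin{fact}(see \cite[Ch.~5]{F-P})\label{tate}
There is a meromorphic function $\wp$ on $k^*$ such that $\wp(t^2u)=\wp(u)=\wp(1/u)$, which has degree two on $k^*/t^{2\Z}$ and is ramified exactly at the classes of $\pm1,\pm t$.
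\end{fact}

After a M\"obius transformation we may assume that $\wp(t)=0$ and $\wp(-t)=\infty$. Put $e_1=\wp(1)$, $e_2=\wp(-1)$ and $Q(x)=(x-e_1)(x-e_2)$. The values $0,\infty,e_1,e_2$ are distinct, and $\wp$ takes each of them with multiplicity two only. Thus $\wp(u)\sim Q(\wp(u))\sim 1$ wherever $u$ is a nonconstant invertible analytic function.

We need to continue $\wp(u)$ into discs on which $u$ is not defined. Let $u$ be an invertible analytic function on the circle $|y|=1$, let $\lambda$ be a monomial and let $\Delta\neq 0$ be analytic on the disc $|y|\leq 1$. We say that $u$ has \emph{type} $(\lambda,\Delta)$ if $u+\lambda^2/u$ extends analytically to the disc and $(u-\lambda^2/u)^2=\Delta q^2$ for some $q$ analytic on the disc. In this case $1/u$ has type $(1/\lambda,\Delta)$.

\begin{lemma}\label{type}
If $u$ is nonconstant and has type $(\lambda,\Delta)$, then $x=\wp(u)$ extends meromorphically to the disc. On the disc we have $x\sim 1$ and $Q(x)\sim\Delta$ if $\lambda$ is even, whereas $x\sim\Delta$ and $Q(x)\sim 1$ if $\lambda$ is odd.
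\end{lemma}
\begin{proof}
The map $u\mapsto Z=u+\lambda^2/u$ is the quotient of $k^*$ by the involution $u\mapsto\lambda^2/u$, and is ramified exactly at $\pm\lambda$. Because $\lambda^2\in t^{2\Z}$, this involution preserves $\wp$, so $\wp(u)=\wp_\lambda(Z)$ for a meromorphic function $\wp_\lambda$ on the line. This function takes the values $\wp(\pm\lambda)$ simply at $Z=\pm2\lambda$, and at all other points it takes $0,\infty,e_1,e_2$ with multiplicity two only. Thus $\wp_\lambda\sim1$ and $Q(\wp_\lambda)\sim Z^2-4\lambda^2$ for even $\lambda$, and the other way round for odd $\lambda$. It remains to substitute for $Z$ the extension of $u+\lambda^2/u$.
\end{proof}

\section{Series with integer coefficients}\label{S-series}

Let $A=\Z[[t]]$. Denote by $\mL$ the ring of series $\sum_{j\in\Z}c_jy^j$ with $c_j\in A$ tending $t$-adically to zero as $|j|\to\infty$. Let $\mL^+$ consist of the series supported on $j\geq 0$, and $\mL^-$ of those supported on $j<0$. Elements of $\mL$ define analytic functions on the circle $|y|=1$ over $k$, and elements of $\mL^+$ define analytic functions on the disc. We write $[f]_{<D}$ for the part of $f$ of degree less than $D$, and $[f]_{\geq D}$ for the rest.

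Consider a map between sets of tuples of such series, congruences being understood coordinatewise. It is \emph{nonexpanding} if it preserves congruence modulo $t^N$ for each $N$, and \emph{contracting} if arguments congruent modulo $t^N$ always have values congruent modulo $t^{N+1}$. A contracting self-map $\Phi$ of a nonempty complete set has a unique fixed point $\xi$, and
$$
\Phi(\xi')\equiv\xi' \pmod{t^N}\quad\text{implies}\quad \xi\equiv\xi'\pmod{t^N}. \leqno(3)
$$
In particular, if $\Phi$ is nonexpanding in some parameters, then so is $\xi$.

The first lemma holds, with the same proof, over the coefficient ring $\Z[Z][[t]]$ in place of $A$.

\begin{lemma}\label{factor}
Let $D\geq 1$, and let $\om,\ob,\chi\in\mL$ satisfy $\om\equiv y^D$, $\ob\equiv0$ and $\chi\equiv 1$ modulo $t$. There is a unique $B\in t\mL^+$ such that
$$
\theta=\chi^{-1}\,\frac{1+B\om}{1+B\ob}
$$
has no terms of degree $\geq D$, and $\theta$ is nonexpanding in $(\om,\ob,\chi)$.

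If $\chi'\equiv\chi(1+t^Nh)$ modulo $t^{N+1}$, where $N\geq1$ and $h\in\mL^+$, then the corresponding series satisfies $\theta'\equiv\theta-t^N[h]_{<D}$ modulo $t^{N+1}$.
\end{lemma}
\begin{proof}
Regard $\theta$ as a function of $B$. Then
$$
\theta(B)-\theta(B')=\frac{(B-B')(\om-\ob)}{\chi(1+B\ob)(1+B'\ob)}\in (B-B')(y^D+t\mL).
$$
Hence $B\mapsto B-y^{-D}[\theta(B)]_{\geq D}$ is a contracting self-map of $t\mL^+$, which gives the first claim. In the second claim $B'\equiv B$ modulo $t^N$, so $\theta'\equiv\theta-t^Nh+(B'-B)y^D$ modulo $t^{N+1}$. Now take the terms of degree less than $D$.
\end{proof}

Here is the link with Section \ref{S-mer}. Suppose that $\om+\ob$ and $\om\ob$ lie in $\mL^+$, and put $\Delta=(\om-\ob)^2$. Say that $u$ has \emph{norm} $\lambda^2$ if $u=p+q\om$ for some $p,q\in\mL^+[1/t]$ with $(p+q\om)(p+q\ob)=\lambda^2$. Norms multiply, and
$$
\frac{1+B\om}{1+B\ob}=\frac{(1+B\om)^2}{1+B(\om+\ob)+B^2\om\ob}
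$$
has norm $1$. If $u$ has norm $\lambda^2$ for a monomial $\lambda$, then $\lambda^2/u=p+q\ob$, so $u$ has type $(\lambda,\Delta)$.

The second lemma will make two functions share a pair of branch points.

\begin{lemma}\label{node}
Let $\eps\in tA$. To every pair $\psi,\chi\in 1+t\mL^+$ one can assign $\phi,\phi'\in 1+\eps\mL^-$ and $\tau\in 1+\eps A$ with the following properties.

1) For $\om=y\psi\phi$ and $\ob=\eps^2/\om$ we have $\om+\ob\in\mL^+$.

2) If $\chi(0)=\tau$, then $\chi\phi'=(1+B\om)/(1+B\ob)$ for some $B\in t\mL^+$.

3) Pairs congruent modulo $t^N$ are assigned triples congruent modulo $\eps t^N$.
\end{lemma}
\begin{proof}
We first work over $\Z[Z][[t]]$, with $tZ$ in place of $\eps^2$. Let $\phi\in1+t\mL^-$ be the fixed point of the contracting map
$$
\phi\mapsto 1-tZy^{-1}\bigl[y^{-1}\psi^{-2}\phi^{-1}\bigr]_{<0}\,.
$$
Then $\psi^{-1}(\om+\ob)=y+tZ[y^{-1}\psi^{-2}\phi^{-1}]_{\geq0}$, which gives 1). Apply Lemma \ref{factor} with $D=1$, let $\theta_\infty$ be the constant term of $\theta$, and put $\phi'=\theta/\theta_\infty$ and $\tau=\chi(0)\theta_\infty$. If $\chi(0)=\tau$ after substituting a value for $Z$, then $\phi'=\theta$, which gives 2).

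For $Z=0$ we have $\phi=1$, $\om=y\psi$ and $\ob=0$. Then $B=(\chi/\chi(0)-1)/(y\psi)$ and $\theta=1/\chi(0)$, so $\phi'=\tau=1$. Thus $\phi-1$, $\phi'-1$ and $\tau-1$ are divisible by $Z$. They are nonexpanding in $(\psi,\chi)$, hence pairs congruent modulo $t^N$ give triples congruent modulo $t^NZ$. Finally substitute $Z=\eps^2/t\in\eps A$.
\end{proof}

\section{Patterns}\label{S-pat}

Throughout this section we fix $D\geq1$ and a polynomial $g=y^{2D}-4R$ with $R\in tA[y]$. Put $m=18D^2$. We are going to construct functions $u_0,\dots,u_4$ on the complement of infinitely many discs, which are indexed by the vertices of a tree.

The tree has a root $*$, two vertices $\gamma$ and $\beta$, and for each $n\geq 1$ a \emph{cluster} number $n$. Each vertex other than the root has a parent and a \emph{level}, and each vertex other than $\gamma$ has an \emph{owner}, as follows.

\medskip
\begin{center}
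\begin{tabular}{l|c|c|c}
vertex $\nu$ & parent $p(\nu)$ & level $\ell(\nu)$ & owner $\ow(\nu)$\\ \hline
$*$ & & & $0$\\
$\gamma$ & $*$ & $0$ & \\
$\beta$ & $*$ & $m$ & $4$\\
{$[n]$} & $*$ & $-2n$ & $1$\\
{$[n,\ell]$}, $\ell$ even & $[n]$ & $\ell$ & $2$\\
{$[n,\ell]$}, $\ell$ odd & $[n,\ell-1]$ & $\ell$ & $3$
\end{tabular}
\end{center}
\medskip

Here $2\leq\ell\leq 4mn$, and the last three rows list the \emph{basic} vertices of cluster $n$.

A \emph{pattern} consists of the following choices.

1) An integer $M_\nu$ for each basic vertex $\nu$.

2) A declaration of each cluster as \emph{closed} or \emph{open}. If cluster $n$ is open, then each of its basic vertices $\nu$ receives $|M_\nu|$ further children, called \emph{buds}. They belong to the cluster and have owner $4$. The pattern assigns to the buds of this cluster distinct levels greater than $4mn$.

3) A \emph{gap} $\eps_\nu\in\{t,t^2,\dots\}$ for each vertex of an open cluster.

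We put $\eps_\nu=0$ in closed clusters and $\eps_\beta=t^{m+1}$. Vertices other than $*$ and $\gamma$ are called \emph{ordinary}. The \emph{clock} of an ordinary vertex is $\cl(\nu)=\ow(p(\nu))$; note that $\cl(\nu)<\ow(\nu)$. Its \emph{sign} $\sigma_\nu$ is $1$ for a basic vertex, $-1$ for $\beta$, and the sign of $M_{p(\nu)}$ for a bud.

Informally, $u_{\ow(\nu)}$ has a simple zero or pole at $\nu$, placed at a point where $u_{\cl(\nu)}$ equals an even monomial. A nonzero gap replaces this point by two branch points common to both functions. A zero or pole of $u_4$ of higher multiplicity would force us to extract roots, so it is split among buds before the gaps are opened.

\medskip

We first place the discs. Given $\eta_\nu\in1+tA$ for all ordinary $\nu$, define the \emph{centres} by
$$
a_*=0,\qquad a_\gamma=1,\qquad a_\nu=a_{p(\nu)}+t^{\ell(\nu)}\eta_\nu\,.
$$
Give each edge of the tree the level of its endpoint further from the root. On the path between distinct vertices $\nu,\mu$ the least level, denoted by $d(\nu,\mu)$, occurs exactly once. Therefore $a_\nu-a_\mu$ is the product of $\pm t^{d(\nu,\mu)}$ and an element of $1+tA$ which is nonexpanding in $\eta$. Put
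$$
r_\nu=1+\max_{\mu\neq\nu}d(\nu,\mu),\qquad y_\nu=(z-a_\nu)/t^{r_\nu}.
$$
For example $r_*=r_\beta=m+1$ and $r_\gamma=1$. The discs $|y_\nu|\leq1$ are pairwise disjoint, and each bounded set meets finitely many of them. By the expansion of a function \emph{at} $\nu$ we mean its expansion in $y=y_\nu$. For $\mu\neq\nu$ we have at $\nu$
$$
z-a_\mu=(a_\nu-a_\mu)\Bigl(1+\frac{t^{r_\nu}y}{a_\nu-a_\mu}\Bigr).
$$
Since $r_\nu,r_\mu>d(\nu,\mu)$, we obtain two estimates.

(a) The last factor lies in $1+t\mL^+$ and is contracting in $\eta$.

(b) The expansion of $1/y_\mu$ at $\nu$ lies in $t\mL^+$ and is contracting in $\eta$. Hence for $\phi\in1+t\mL^-$ the expansion of $\phi(y_\mu)$ at $\nu$ lies in $1+t\mL^+$ and is contracting in $(\eta,\phi)$.

By Hensel's lemma there are roots $\om_*\equiv y$ and $\om_\gamma\equiv y^D$ (modulo $t$) in $\mL$ of the polynomials
$$
Z^2-yZ+t^{2m}\qquad\text{and}\qquad Z^2-y^DZ+R\,,
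$$
respectively. The other roots $\ob_*$ and $\ob_\gamma$ lie in $t\mL$, and $\om_*/y\in1+t^{2m}\mL^-$. Put $\Omega=t^{m+1}\om_*(y_*)$, which is $z$ times a series of the kind considered in (b). Let $\Omega_0=\Omega_1=\Omega_4=\Omega$ and $\Omega_2=\Omega_3=t$.

A \emph{state} $\xi$ of a pattern consists of $\theta_0,\dots,\theta_4\in1+t(A+\mL^-)$, of $\phi_\gamma\in1+t\mL^-$, and of $\phi_\nu,\phi'_\nu\in1+t\mL^-$ and $\tau_\nu\in1+tA$ for each ordinary $\nu$. Given $\xi$ and $\eta$, set
$$
u_i=\Omega_i\,\theta_i(y_*)\,K_i\prod_{\ow(\nu)=i}\bigl((1-z/a_\nu)\,\phi_\nu(y_\nu)\bigr)^{\sigma_\nu}\prod_{\cl(\nu)=i}\phi'_\nu(y_\nu)\,, \leqno(4)
$$
where the products run over ordinary vertices, $K_i=1$ for $i\leq3$, and
$$
K_4=\phi_\gamma(y_\gamma)\prod_{\nu\text{ in a closed cluster}}(1-z/a_\nu)^{M_\nu}.
$$
On a fixed bounded set the factors coming from cluster $n$ tend uniformly to $1$ as $n\to\infty$. So the products converge to invertible analytic functions on the complement $V$ of the open discs $|y_\nu|<1$, and their expansions at each vertex converge $t$-adically. These expansions have the form
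$$
\begin{array}{ll}
u_i=\Omega_i\,\chi_{*,i}\,\theta_i & \text{at } *,\\[1mm]
u_4=-t^m\chi_\gamma\,\phi_\gamma & \text{at } \gamma,\\[1mm]
u_{\ow(\nu)}^{\sigma_\nu}=\kappa_\nu\, y\,\psi_\nu\,\phi_\nu,\qquad u_{\cl(\nu)}=\lambda_\nu\,\chi_\nu\,\phi'_\nu \quad & \text{at an ordinary } \nu.
\end{array} \leqno(5)
$$
Here all the series $\chi$ and $\psi$ lie in $1+t\mL^+$ and are nonexpanding in $(\xi,\eta)$, while $\kappa_\nu$ and $\lambda_\nu$ are monomials depending on the pattern alone.

These monomials are easy to compute: at $\nu$ the factor $\Omega$ contributes the exponent $d(\nu,*)$, and a factor $1-z/a_\mu$ with $\mu\neq\nu$ contributes $d(\nu,\mu)-d(*,\mu)$. We find $\lambda_\beta=t^m$, $\kappa_\beta\eps_\beta=-t^2$ and $\lambda_{[n]}=t^{-2n}$. For $\nu=[n,\ell]$ with even $\ell$ all contributions to $\lambda_\nu$ are even. For odd $\ell$ exactly two are odd, those of $\Omega_2$ and of the parent. Thus $\lambda_\nu$ is even unless $\nu$ is a bud. For a bud the exponent of $\lambda_\nu$ is $\ell(\nu)$ plus an integer depending only on the parent. Note also that cluster $n$ contributes nothing to the monomials at $\beta$ or in clusters with smaller numbers.

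We call a pattern \emph{even} if $\lambda_\nu$ and $\kappa_\nu\eps_\nu$ are even for all vertices of its open clusters.

\begin{lemma}\label{centres}
For each state $\xi$ there is a unique $\eta$ such that $\chi_\nu(0)=\tau_\nu$ for all ordinary $\nu$. It is nonexpanding in $\xi$.
\end{lemma}
\begin{proof}
Let $p=p(\nu)$ and $j=\cl(\nu)\leq3$. The function $u_j$ contains the factor $z-a_p$ exactly once, and this contributes $\eta_\nu$ to $\chi_\nu(0)$. Write $\chi_\nu(0)=\eta_\nu\rho_\nu(\xi,\eta)$.

Any other linear factor $z-a_\mu$ of $u_j$ has $\ow(\mu)\leq j$, and the table shows that $d(p,\mu)<\ell(\nu)$. Its value at $a_\nu$ is
$$
(a_p-a_\mu)\bigl(1+t^{\ell(\nu)}\eta_\nu/(a_p-a_\mu)\bigr),
$$
where the second factor is contracting in $\eta$. The centres $a_p$ and $a_\mu$ involve only coordinates of $\eta$ with owner at most $j$. The series in (4) give factors which are contracting in $\eta$ by (b).

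Thus if $\eta\equiv\eta'$ modulo $t^N$, and modulo $t^{N+1}$ at all vertices with owner less than $\ow(\nu)$, then the values of $\rho_\nu$ agree modulo $t^{N+1}$. The owners of ordinary vertices are $1,2,3,4$, so the fourth iterate of the nonexpanding map $\eta\mapsto(\tau_\nu/\rho_\nu)_\nu$ is contracting. This iterate is nonexpanding in $\xi$, and both claims follow.
\end{proof}

From now on $\eta$ is determined by $\xi$ in this way. We define a new state $\Phi(\xi)$ as follows.

1) The new $\theta_i$ is given by Lemma \ref{factor} for $\om_*,\ob_*,\chi_{*,i}$, with $1$ in place of $D$.

2) Let $\theta$ be given by Lemma \ref{factor} for $\om_\gamma,\ob_\gamma,\chi_\gamma$. The new $\phi_\gamma$ is $1+[\theta]_{<0}$.

3) The new $(\phi_\nu,\phi'_\nu,\tau_\nu)$ is given by Lemma \ref{node} for $\eps_\nu,\psi_\nu,\chi_\nu$.

The part discarded in 2), namely $\df(\xi)=[\theta]_{\geq0}-1$, is called the \emph{defect}. It is a polynomial in $y$ over $A$ of degree less than $D$, and it is nonexpanding in $\xi$.

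The map $\Phi$ is contracting. In 1) this holds because $\chi_{*,i}$ is a product of factors as in (a) and (b) and their inverses. In 2) it follows from the last claim of Lemma \ref{factor}, since $h$ has no negative terms. In 3) it follows from Lemma \ref{node}. Hence each pattern $\mP$ has a unique fixed state, whose defect we denote by $\df(\mP)$. In this state $\phi_\nu=\phi'_\nu=\tau_\nu=1$ throughout the closed clusters.

We need to know how the defect responds to a change of pattern. Let $\mP'$ arise from $\mP$ by changing the $M_\nu$ in some closed clusters and by opening some closed clusters, where each cluster concerned has a larger number than every open cluster of $\mP$. Extend the fixed state $\xi$ of $\mP$ to a state of $\mP'$ by putting $(1,1,1)$ at the new buds. The equations of Lemma \ref{centres} for the old vertices do not change. So the old centres and $u_0,\dots,u_3$ stay the same, while $u_4$ is multiplied by a product $v$ of integer powers of factors $1-z/a_\mu$ from the clusters concerned.

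\begin{lemma}\label{compare}
In this situation let $N\geq2$, and let $h\in A[y]$ have degree less than $D$. Suppose that the following congruences hold modulo $t^N$.

1) $v\equiv 1$ at $*$ and at $\beta$, and $v\equiv1+t^{N-1}h$ at $\gamma$.

2) $\eps_\nu(v-1)\equiv0$ at each vertex $\nu$ of an open cluster of $\mP$.

3) $\eps_\nu\equiv0$ for each vertex $\nu$ of a newly opened cluster.

Then $\df(\mP')\equiv\df(\mP)-t^{N-1}h$ modulo $t^N$.
\end{lemma}
\begin{proof}
Let $\Phi'$ be the map attached to $\mP'$. Lemmas \ref{factor} and \ref{node} show that $\Phi'(\xi)\equiv\xi$ modulo $t^N$, and that the defect of $\xi$ computed in $\mP'$ is congruent to $\df(\mP)-t^{N-1}h$. By (3) the fixed state of $\mP'$ is congruent to $\xi$, and the defect is nonexpanding.
\end{proof}

We come to the central step of the paper.

\begin{prop}\label{zero}
There is an even pattern with all clusters open and with zero defect.
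\end{prop}
\begin{proof}
We construct even patterns $\mP_1,\mP_2,\dots$ such that the open clusters of $\mP_s$ are those with $n\leq(s-1)D$, all $M_\nu$ vanish in its closed clusters, and $\df(\mP_s)\equiv0$ modulo $t^{sm}$. The gaps in cluster $n$ will always be divisible by $t^{D(2n+1)+1}$.

In $\mP_1$ all clusters are closed. Consider the state $\xi$ with all entries equal to $1$. Since $\Omega/z\equiv1$ modulo $t^{2m}$, we get $\eta_\beta\equiv1$ and $\chi_\gamma=\eta_\beta\,\Omega/(z-a_\beta)\equiv1$ modulo $t^m$. Moreover $\chi_{*,i}(0)=1$, and modulo $t^m$ we have $\om_*\equiv y$, $\ob_*\equiv0$ and $\eps_\beta\equiv0$. It follows that $\Phi(\xi)\equiv\xi$ and $\df(\xi)\equiv0$, whence $\df(\mP_1)\equiv0$ modulo $t^m$.

Suppose that $\mP_s$ has been constructed. We work with the $D$ clusters whose numbers lie in $I=\{(s-1)D+1,\dots,sD\}$. Write $a_n$ for $a_{[n]}$, and put $H=sm/6=3sD^2$, so that $H\geq D(2n+1)$ for $n\in I$. Let $\mO$ be the $t$-adic completion of $A[t^{2(s-1)D}z]$. Its elements have expansions in $\mL^+$ at $*,\beta,\gamma$ and at all vertices of open clusters. We have $z\in t^{-H}\mO$, and $1-z/a_\mu\in1+t\mO$ for $\mu$ in the working clusters.

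\emph{Step 1. Removing one digit.} Let $sm\leq L<(s+1)m$ and suppose that the current defect is $t^Lh$ with $h\in A[y]$. We make it divisible by $t^{L+1}$ by changing the $M_\nu$ in the working clusters, which remain closed. All centres below are those of the current fixed state.

Put $P(z)=t^Lh((z-1)/t)$ and $J=L-H$. Since $\deg P<D$, we can write
$$
\frac{P(z)}{\prod_{n\in I}(1-z/a_n)}=\sum_{n\in I}\frac{C_n}{1-z/a_n}\,,\qquad
C_n=\frac{P(a_n)}{\prod_{n'\neq n}(1-a_n/a_{n'})}\,.
$$
Here $P(a_n)\in t^{L-D(2n+1)}A$ and each $(1-a_n/a_{n'})^{-1}$ lies in $A$, so $C_n\in t^JA$.

For $\nu=[n,\ell]$ put $\delta_\nu=1/a_{p(\nu)}-1/a_\nu\in t^{\ell+4n}(1+tA)$. We have $J\geq5H\geq4n+2$ and $2J<2(s+1)m\leq4mn$. Therefore cluster $n$ contains a vertex $[n,\ell]$ with $\ell+4n=j$ for every $j$ such that $J\leq j<2J$. Using these vertices only, choose integers $m_\nu$, one power of $t$ after another, so that
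$$
\sum_{\nu\text{ in cluster }n}m_\nu\delta_\nu\equiv C_n\pmod{t^{2J}}.
$$
For each of them add $m_\nu$ to $M_\nu$ and subtract it from $M_{p(\nu)}$. This multiplies $u_4$ by
$$
v=\prod_\nu\Bigl(\frac{1-z/a_\nu}{1-z/a_{p(\nu)}}\Bigr)^{m_\nu}=\prod_\nu\Bigl(1+\frac{z\,\delta_\nu}{1-z/a_{p(\nu)}}\Bigr)^{m_\nu}.
$$
In cluster $n$ we have $1/a_{p(\nu)}\equiv1/a_n$ modulo $t^{J-1}$. So replacing $a_{p(\nu)}$ by $a_n$ in the last product, and dropping the terms of degree at least two in the $\delta_\nu$, causes an error in $z^2t^{2J-1}\mO\subseteq t^{2L-4H-1}\mO$. As $L\geq6H\geq4H+2$, we obtain
$$
v\equiv1+\frac{zP(z)}{\prod_{n\in I}(1-z/a_n)}\pmod{t^{L+1}\mO}.
$$

At $\gamma$ we have $z=1+ty$, so $v\equiv1+t^Lh(y)$ modulo $t^{L+1}$. At $*$ and $\beta$ we have $zP(z)\in t^{m+L-D}\mL^+\subseteq t^{L+1}\mL^+$. At a vertex $\nu$ of an open cluster number $n$ we have $zP(z)\in t^{L-D(2n+1)}\mL^+$, so $\eps_\nu(v-1)$ is divisible by $t^{L+1}$. By Lemma \ref{compare} the new defect is divisible by $t^{L+1}$.

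\emph{Step 2. Opening the clusters.} After $m$ applications of Step 1 the defect is divisible by $t^N$, where $N=(s+1)m>H$. Now open the working clusters. Give the buds of cluster $n$ distinct levels greater than $N$ and $4mn$, with parities making their $\lambda_\nu$ even. Then for each vertex $\nu$ of these clusters choose $\eps_\nu\in\{t^N,t^{N+1}\}$ so that $\kappa_\nu\eps_\nu$ is even. The monomials in the earlier clusters are not affected, so the resulting pattern $\mP_{s+1}$ is even.

This time $v$ is a product of factors $\bigl((1-z/a_\nu)/(1-z/a_{p(\nu)})\bigr)^{\pm1}$ over the new buds. Each of them lies in $1+t^N\mO$, because $1/a_{p(\nu)}-1/a_\nu\in t^{N+4n}A$ and $t^{4n}z\in\mO$. Lemma \ref{compare} with $h=0$ gives $\df(\mP_{s+1})\equiv0$ modulo $t^N$.

\emph{Step 3. The limit.} No cluster is altered once it is open, so the $\mP_s$ define an even pattern $\mP$ with all clusters open. Compare it with $\mP_{s+1}$, taking $N=2sD$ and $h=0$. The multiplier $v$ is the product of the $(1-z/a_\mu)^{\sigma_\mu}$ over the buds of clusters with numbers greater than $sD$. It is congruent to $1$ modulo $t^N$ at $*,\beta,\gamma$. It is congruent to $1$ modulo $t^{N-2n}$ at the vertices of cluster $n\leq sD$, whose gaps are divisible by $t^{2n}$. The later gaps are divisible by $t^N$. Thus $\df(\mP)\equiv\df(\mP_{s+1})\equiv0$ modulo $t^{2sD}$ for every $s$.
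\end{proof}

\section{Undecidability}\label{S-undec}

We can now solve equation (1).

\begin{prop}\label{solve}
Let $G_0\in\Q(T)$ be nonzero and of even order at $T=\infty$. Then there are $a,b,c\in k$ with $acF(b)\neq0$ such that (1), with $G=G_0(b+a/(z-c))$ and with $e_1,e_2$ as in Section \ref{S-mer}, has a solution in $\mM$.
\end{prop}
\begin{proof}
Multiplying by a square in $k(T)$, we may assume that $G_0$ is a monic polynomial $T^{2D}+\sum_{j=1}^{2D}q_jT^{2D-j}$ over $\Q$ with $D\geq1$. Choose a positive integer $N$ with $Nq_j\in4\Z$ for all $j$. Let $m=18D^2$ and
$$
c=2t^{2m+1},\qquad y=\frac{z-1}{t}\,,\qquad T=\frac{y}{Nt(z-c)}\,.
$$
Then $T=b+a/(z-c)$ with $b=1/(Nt^2)$ and $a=(c-1)b\neq0$, and $F(b)\neq0$ because $|b|>1$. Since $z-c=1+ty-c\in A[y]$, the polynomial
$$
g=(Nt(z-c))^{2D}\,G_0(T)
$$
has the form $y^{2D}-4R$ with $R\in tA[y]$. Its degree is $2D$, so all its zeros lie in $|y|<1$. Furthermore $g\sim G$.

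Take for this $g$ the pattern of Proposition \ref{zero}, its fixed state, and the functions $u_i$ on $V$. By (5) each $u_i$ is nonconstant on the boundary circle of a vertex it owns. As $V$ is an increasing union of connected affinoids, $u_i$ is nonconstant on every boundary circle. We read off the types from (5), using the remarks on norms in Section \ref{S-series}.

At $*$ the product $\chi_{*,i}\theta_i$ has norm $1$ with respect to $\om_*$, while $\Omega_i$ has norm $t^{4m+2}$ or $t^2$. So each $u_i$ has type $(\lambda,y_*^2-4t^{2m})$ with odd $\lambda$. Note that $y_*^2-4t^{2m}$ is a constant multiple of $z^2-c^2$.

At $\gamma$ the defect vanishes, so $\phi_\gamma$ is the whole series $\theta$ of Lemma \ref{factor}, and $\chi_\gamma\phi_\gamma$ has norm $1$ with respect to $\om_\gamma$. Thus $u_4$ has type $(t^m,g)$, and $t^m$ is even.

At an ordinary vertex $\nu$ put $\om=y_\nu\psi_\nu\phi_\nu$ and $\Delta_\nu=(\om-\eps_\nu^2/\om)^2$. By Lemmas \ref{node} and \ref{centres}, $u_{\ow(\nu)}^{\sigma_\nu}=\kappa_\nu\om$ has type $(\kappa_\nu\eps_\nu,\Delta_\nu)$, and $u_{\cl(\nu)}$ has type $(\lambda_\nu,\Delta_\nu)$. Both monomials are even.

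In all remaining cases $u_i$ is analytic and invertible on the whole disc of the vertex.

By Lemma \ref{type} and Fact \ref{square} each $\wp(u_i)$ extends to an element $x_i\in\mM$. Odd orders of $x_i$ occur only in the disc of $*$, and $x_i\sim z^2-c^2$. Hence $x_i=(z^2-c^2)f_i^2$ with $f_i\in\mM$. The product $\prod_iQ(x_i)$ has even orders on $V$ and on the disc of $*$. It also has even orders on the disc of an ordinary vertex, where $\Delta_\nu$ is counted twice. On the disc of $\gamma$ it has the same parities as $g$. So $\prod_iQ(x_i)\sim g\sim G$, and Fact \ref{square} provides $w$.
\end{proof}

This gives the main theorem.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value and of residue characteristic zero. Then $\Z$ is Diophantine, with coefficients in $\Z[z]$, in the field $\mM$ of meromorphic functions on $k$. There is no algorithm deciding whether a polynomial equation over $\Z[z]$ has a solution in $\mM$.
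\end{theorem}
\begin{proof}
Being nonzero is a Diophantine condition in any field, and being constant is Diophantine by Lemma \ref{denef}. Equations $p=0$ and $q=0$ can be combined into $p^2-zq^2=0$, because $z$ is not a square. So it suffices to prove that $n\in\mM$ is an integer if and only if either $n=0$ or the following holds.

\emph{The element $n$ is constant, and there are constants $a,b,c,e_1,e_2$ with $ac\,e_1e_2F(b)\neq0$ and a solution $X,Y$ of (2) for $T=b+a/(z-c)$, such that (1) is solvable for}
$$
G=1+Th^2,\qquad h=\frac{X}{TY}-n\,.
$$

Suppose that this condition holds. Each $x_i=(z^2-c^2)f_i^2$ either vanishes at $c$ or has a pole there. In both cases $x_i-e_1$ and $x_i-e_2$ have the same finite order at $c$. Hence $G\neq0$ and $\ord_cG$ is even. If $\ord_ch\leq0$, then $\ord_cG=2\ord_ch-1$ would be odd. So $h$ vanishes at $c$, and $n\in\Z$ by Lemma \ref{denef}.

Conversely let $n$ be a nonzero integer, and let $X,Y\in\Q(T)$ come from multiplication by $n$ on $E$. Then $h\in\Q(T)$ vanishes at $T=\infty$, so $G_0=1+Th^2$ has order zero there. Proposition \ref{solve} supplies the constants and a solution of (1).

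The last claim now follows from the unsolvability of Hilbert's tenth problem over $\Z$ \cite{Mat}.
\end{proof}

For the first order theory the name for $z$ can be dropped.

\begin{cor}\label{pure}
The set $\Z$ is definable in $\mM$ in the language of rings without parameters, and the theory of the field $\mM$ is undecidable.
\end{cor}
\begin{proof}
For $f\in\mM$ let $Z_f$ be the set defined by the formula of Theorem \ref{main} with $f$ in place of $z$. Then $\Z$ is the intersection of those $Z_f$ which are subrings of $\mM$.
\end{proof}

\section{Conclusions}

The construction of Section \ref{S-pat} takes place over $\Z((t))$, and the field $k$ enters only through the choice of $t$. Thus nothing in the proof depends on the residue characteristic being zero; the point is that the proof never needs a nonzero integer to be small in $k$.

Equation (1) is a necessary condition for even order at $c$ for all $G$, but we have solved it only for $G$ coming from $\Q(T)$. For other coefficients the digits of the defect need not be integers, and our corrections cannot reach them. So we have avoided the predicate used in \cite{Vid} without defining it.

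\begin{ques}
In residue characteristic zero, is the set of functions vanishing at the origin Diophantine in $\mM$?
\end{ques}

Finally, the solutions of (1) found here are transcendental, since each further digit of the defect is paid for with new branch points. The method therefore says nothing about the field $k(z)$ of rational functions.

\begin{thebibliography}{99}

\bibitem{Ber} V.G. Berkovich, Spectral Theory and Analytic Geometry over Non-Archimedean Fields, Math. Surveys Monogr., Vol.~33, Amer. Math. Soc., 1990.

\bibitem{Den} J. Denef, The Diophantine problem for polynomial rings and fields of rational functions, Trans. Amer. Math. Soc., \textbf{242} (1978), 391--399.

\bibitem{F-P} J. Fresnel, M. van der Put, Rigid Analytic Geometry and its Applications, Progr. Math., Vol.~218, Birkh\"auser, 2004.

\bibitem{H-S} D. Harbater, K.F. Stevenson, Patching and thickening problems, J. Algebra, \textbf{212} (1999), 272--304.

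\bibitem{K-R} K.H. Kim, F.W. Roush, Diophantine unsolvability over $p$-adic function fields, J. Algebra, \textbf{176} (1995), 83--110.

\bibitem{Koe} J. Koenigsmann, Undecidability in number theory, arXiv:1309.0441.

\bibitem{L-P} L. Lipshitz, T. Pheidas, An analogue of Hilbert's tenth problem for $p$-adic entire functions, J. Symbolic Logic, \textbf{60} (1995), 1301--1309.

\bibitem{Mat} Yu.V. Matiyasevich, The Diophantineness of enumerable sets, Dokl. Akad. Nauk SSSR, \textbf{191} (1970), 279--282.

\bibitem{Pas} H. Pasten, Definability of Frobenius orbits and a result on rational distance sets, Monatsh. Math., \textbf{182} (2017), 99--126.

\bibitem{Tra} M. Traizet, Opening infinitely many nodes, J. Reine Angew. Math., \textbf{684} (2013), 165--186.

\bibitem{Vid} X. Vidaux, An analogue of Hilbert's 10th problem for fields of meromorphic functions over non-Archimedean valued fields, J. Number Theory, \textbf{101} (2003), 48--73.

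\end{thebibliography}

\end{document}
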